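# DIFFERENCE CONNECTIONS AND ALGEBRAIC INDEPENDENCE FOR ANY NUMBER OF OPERATORS

Claude

*Autonomous unpublished manuscript*

**Contents**

Introduction.

**I. Connections, Galois groups and formal solutions.**
1. Translations and dilations.
2. Galois groups.
3. Algebras of formal solutions.

**II. Disjointness for one operator.**
1. Singular points and slopes.
2. When the formal group is the whole group.
3. The criterion and two applications.
4. Differentially algebraic series.

**III. Several operators.**
1. Mixing.
2. The independence theorems.
3. Examples and limits.

## Introduction.

Solutions of functional equations attached to unrelated operators are expected to be algebraically independent. For linear difference and $q$-difference equations this is known for two series and two operators. A simple example shows what remains open.

Consider the Tschakaloff series
$$T_q=\sum_{n\ge0}q^{n(n-1)/2}x^{-n},\qquad T_q(x)=1+x^{-1}T_q(x/q).$$
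Any two of the divergent series $T_2,T_3,T_6$ are algebraically independent over $\mathbf C(x)$, by a theorem of Adamczewski, Dreyfus, Hardouin and Wibmer [ADHW24]. Three questions arise.

*i)* Are all three independent? Does the same hold for any number of pairwise independent operators?

*ii)* If several series are given for each operator, does every algebraic relation follow from relations involving one operator at a time?

*iii)* Can one combine difference, $q$-difference and differential equations in such a statement?

We answer the three questions affirmatively. Put $K=\mathbf C(x)$ and $F=\mathbf C((1/x))$. An *operator* is a translation $x\mapsto x+h$ with $h\neq0$, or a dilation $x\mapsto qx$ with $q\in\mathbf C^*$ not a root of unity. Two operators are *commensurable* if they have a common nontrivial power. Let $\mathcal S_\sigma\subset F$ be the $K$-algebra of series satisfying a linear $\sigma$-difference equation over $K$. Let $\mathcal D\subset F$ be the field of series satisfying an algebraic differential equation over $K$.

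**Theorem A.** *If $\sigma_1,\dots,\sigma_r$ are pairwise incommensurable operators, the multiplication map*
$$\mathcal D\otimes_K\mathcal S_{\sigma_1}\otimes_K\cdots\otimes_K\mathcal S_{\sigma_r}\longrightarrow F$$
*is injective. In particular, any series $f_i\in\mathcal S_{\sigma_i}\setminus K$, $1\le i\le r$, are algebraically independent over $\mathcal D$.*

One of the difference equations may also be nonlinear.

**Theorem B.** *Let $\gamma,\sigma_1,\dots,\sigma_r$ be pairwise incommensurable operators. Assume that $\gamma$ is a dilation, or that all of them are translations. Let $E\subset F$ be an extension of $K$ of finite transcendence degree with $\gamma E\subset E$. Then $E\otimes_K\mathcal S_{\sigma_1}\otimes_K\cdots\otimes_K\mathcal S_{\sigma_r}\to F$ is injective.*

The first results of this kind concerned a single series satisfying two linear equations: see Ramis [Ra92], Bézivin–Boutabaa [BB92] and Schäfke–Singer [SS19]. Adamczewski, Dreyfus and Hardouin [ADH21] proved that $\mathcal S_\sigma\cap\mathcal D=K$. We use their theorem, but only to include the factor $\mathcal D$.

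The closest work is [ADHW24]. It treats two series, for two translations or for two dilations, in the latter case with a restriction on the moduli of the multipliers. Its starting point is that a relation between $f_1$ and $f_2$ forces an algebraic $\sigma_2$-equation on $f_1$. A relation among three series supplies no such equation. For Mahler series with algebraic coefficients, Adamczewski and Faverjon [AF20] obtained independence for any number of operators by studying values at algebraic points. To our knowledge, the case of three or more translations or dilations was open.

We use the standard Tannakian theory of difference modules; see André [An01], in which a difference equation is a connection with values in a non-commutative bimodule of differentials. Tensor operations and Galois groups then have one description for all operators, and they are functorial in the coefficient ring. We compare the group over $K$ with the group over $F$, and we treat the Lie algebra of a Galois group as a connection in its own right.

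Here is the plan. Chapter I identifies algebras of formal solutions with algebras of functions on homogeneous spaces. Chapter II gives a criterion for two such algebras, attached to the same operator, to be linearly disjoint. It shows that a large power of another operator moves any finite set of solutions to a position independent of any given one. In Chapter III this property, which we call mixing, allows an induction on the number of operators.

## § I. Connections, Galois groups and formal solutions.

### 1. Translations and dilations.

**1.1.** An operator $\sigma$ acts by $f\mapsto f\circ\sigma$ on $K$, $\mathcal D$ and $F$, with fixed field $\mathbf C$. A series $f$ belongs to $\mathcal S_\sigma$ when the $\sigma^nf$ span a finite-dimensional $K$-space. Hence $\mathcal S_\sigma=\mathcal S_{\sigma^n}$ for $n\ne0$. We also write $\mathcal S_c$, where $c$ is the commensurability class of $\sigma$.

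Every finite subset of $\mathcal S_\sigma$ lies in a finitely generated subalgebra on which $\sigma$ is an automorphism.

**Lemma 1.1.1.** *The field $K$ is algebraically closed in the fraction field of $\mathcal S_\sigma$.*

*Proof.* Take a finitely generated subalgebra as above, and let $K'$ be the algebraic closure of $K$ in its fraction field. Then $K'/K$ is finite and $\sigma K'=K'$. The branch locus is finite and $\sigma$-stable, so it lies in $\{0,\infty\}$. Thus $K'=\mathbf C(x^{1/n})$, and $n=1$ because $K'\subset F$. ∎

### 2. Galois groups.

**2.1.** Let $K'$ be $K$, $\mathcal D$ or $F$; for a dilation we also allow $\mathbf C((x))$. Following [An01], I.4, put
$$\Omega^1=dx\cdot K',\qquad f\,dx=dx\,\sigma(f),\qquad df=dx\,\frac{\sigma f-f}{\sigma x-x}.$$
A rigid connection for this calculus is the same as a finite-dimensional $K'$-space with a bijective $\sigma$-semilinear map, again denoted $\sigma$. We call it a *$\sigma$-module*. Modules are over $K$ unless stated otherwise.

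Let $\langle M\rangle$ be the category generated by $M$ under sums, tensor products, duals and subquotients. We use the following facts ([An01], II.5.3.2, III.2.3, III.4.2–4.3; see also [vdPS97] and [DM82], 2.21).

*a)* The category $\langle M\rangle$ is Tannakian over $\mathbf C$. It has a fibre functor $\omega$, unique up to isomorphism, which identifies it with the representations of an algebraic group $G=\mathrm{Gal}(M)\subset GL(\omega M)$.

*b)* For $P\in\langle M\rangle$, the map $G\to\mathrm{Gal}(P)$ is surjective.

*c)* Extending scalars to $K'$, or replacing $\sigma$ by $\sigma^n$, replaces $G$ by a closed subgroup.

We call $L=\mathrm{Gal}(M\otimes F)\subset G$ the *formal group* of $M$. Fibre functors are chosen over $F$ and then restricted.

By Chevalley's theorem, a closed subgroup is the stabilizer of a line in some representation. This gives:

*d)* If every rank one submodule of $P\otimes K'$ is defined over $K$, for all $P\in\langle M\rangle$, then $\mathrm{Gal}(M\otimes K')=G$.

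**2.2.** Call $M$ *saturated* if its group does not decrease when $\sigma$ is replaced by any $\sigma^n$, $n\neq0$. Passing to $\sigma^n$ is then an equivalence between the categories generated by $M$. Every module becomes saturated for a suitable power of $\sigma$: minimize first the dimension of the group, then its number of components.

### 3. Algebras of formal solutions.

**3.1.** Let $\mathcal S(M)\subset F$ be the sum of the images of all $K$-linear $\sigma$-equivariant maps $P\to F$, with $P\in\langle M\rangle$. It is an algebra and an ind-object of $\langle M\rangle$. The algebra $\mathcal S_\sigma$ is the directed union of the $\mathcal S(M)$. The following description is in the spirit of [An14].

**Proposition 3.1.1.** *The $G$-algebra $\omega\mathcal S(M)$ is $\mathcal O(G/L)$.*

*Proof.* For $P\in\langle M\rangle$, Frobenius reciprocity gives
$$\mathrm{Hom}(P,\mathcal S(M))=\mathrm{Hom}_{F,\sigma}(P\otimes F,F)=\mathrm{Hom}_L(\omega P,\mathbf C)=\mathrm{Hom}_G(\omega P,\mathcal O(G/L)).$$
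These identifications are natural in $P$ and compatible with tensor products. ∎

**Corollary 3.1.2.** *If $\mathrm{Gal}(M\otimes\mathcal D)=G$, then $\mathcal D\otimes_K\mathcal S(M)\to F$ is injective.*

*Proof.* The proposition also holds over $\mathcal D$, with the same proof. The fibre functor sends $\mathcal D\otimes\mathcal S(M)\to\mathcal S(M\otimes\mathcal D)$ to the identity of $\mathcal O(G/L)$. ∎

**3.2.** For two modules we use Goursat's argument, as Kolchin did in [Ko68]. Let $G=\mathrm{Gal}(M\oplus N)$, with formal group $L$. Let $U_M,U_N$ be the kernels of its actions on $\omega M$ and $\omega N$, and put
$$H=G/U_MU_N.$$
The representations of $H$ are the objects of $\langle M\rangle\cap\langle N\rangle$. Since $H$ is a quotient of both $\mathrm{Gal}(M)$ and $\mathrm{Gal}(N)$, *the module corresponding to $\mathrm{Lie}\,H$ is a subquotient of both $\mathrm{End}\,M$ and $\mathrm{End}\,N$.*

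**Lemma 3.2.1.** *If $L\to H$ is surjective, then $\mathcal S(M)\otimes_K\mathcal S(N)\to F$ is injective.*

*Proof.* By 3.1.1, multiplication corresponds to pullback of functions along
$$G\to G/U_ML\times G/U_NL.$$
This map is surjective. Indeed $G=U_MU_NL$. Given $g_1,g_2$, write $g_1^{-1}g_2=u_Mu_Nl$; then $g_1u_M$ maps to the pair of their classes. ∎

**3.3.** Transcendence degrees are dimensions of orbits.

**Lemma 3.3.1.** *Let $P\in\langle M\rangle$, and let $Q\subset P\otimes F$ be a submodule. The ratios of its Plücker coordinates generate over $K$ a field of transcendence degree $\dim(G\cdot\omega Q)$, where $G=\mathrm{Gal}(M)$. In particular $\mathrm{trdeg}_K\mathcal S(M)\le\dim G$.*

*Proof.* Taking an exterior power, assume that $Q$ is a line. The forms of degree $d$ over $K$ vanishing on $Q$ make up the largest submodule $I_d\subset\mathrm{Sym}^dP^\vee$ that annihilates $Q$. So $\omega I_d$ is the largest $G$-stable subspace annihilating $\omega Q$. The $K$-Zariski closure of $Q$ and the closure of $G\cdot\omega Q$ therefore have the same Hilbert function.

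Finitely many elements of $\mathcal S(M)$ lie in the image of one map $\varphi:P\to F$. For the last assertion, apply the first to the line spanned by $(1,\varphi)$ in $(K\oplus P^\vee)\otimes F$. ∎

## § II. Disjointness for one operator.

*In this chapter $X=\mathbf A^1$ if $\sigma$ is a translation, and $X=\mathbf G_m$ if $\sigma$ is a dilation. The letter $v$ denotes a point of $\mathbf P^1\setminus X$, and $F_v$ is the completion of $K$ at $v$. Thus $F_\infty=F$.*

### 1. Singular points and slopes.

**1.1. Singular points** (compare [vH99]). Fix a basis of a module $P$. For $c\in X$, let $\Lambda_c$ be its span over the local ring $\mathcal O_c\subset K$. We have $\sigma(\Lambda_{\sigma c})=\Lambda_c$ for all but finitely many $c$. Since orbits in $X$ are infinite, the lattices
$$P_c^+=\sigma^n(\Lambda_{\sigma^nc}),\qquad P_c^-=\sigma^{-n}(\Lambda_{\sigma^{-n}c})\qquad(n\gg0)$$
depend neither on $n$ nor on the basis. Put
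$$\Sigma(P)=\{c\in X: P_c^+\ne P_c^-\}.$$

This is a finite union of $\sigma$-orbits. It does not change when $\sigma$ is replaced by a nontrivial power. Using adapted bases, one sees that the lattices $P_c^\pm$ are compatible with sums, tensor products, duals, submodules and quotients. Hence $\Sigma(P)\subset\Sigma(M)$ for $P\in\langle M\rangle$.

If $\Sigma(P)=\emptyset$, then $P_c^+=\Lambda_c$ for all but finitely many $c$. The $P_c^+$ then define a $\sigma$-stable vector bundle on $X$ with generic fibre $P$. In rank one this bundle is free, so $P$ has a basis $e$ with $\sigma e=ue$ and $u\in\mathcal O(X)^\times$.

**1.2. Slopes.** The operator $\sigma$ is an isometric automorphism of $F_v$. We use the slope decomposition over such a field ([Ke10], §14.4).

Every module over $F_v$ is uniquely a direct sum of *pure* modules with distinct rational slopes. The decomposition is functorial and exact. Slopes add under tensor product, change sign under duality, and are multiplied by $n$ on passing to $\sigma^n$. The rank one module $\sigma e=ue$ has slope $\mathrm{ord}_v u$. A module is pure of slope zero exactly when it has a lattice $\Lambda$ with $\sigma\Lambda=\Lambda$.

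The *degree* of a pure module is its slope times its rank. It is the slope of the determinant, hence an integer. We say that a module over $K$ *has zero slopes* if it is pure of slope zero at every $v$.

After clearing denominators, slopes grade the fibre functor on $\langle M\otimes F_v\rangle$. They define a central cocharacter
$$\nu_v:\mathbf G_m\to L_v=\mathrm{Gal}(M\otimes F_v).$$
We embed each $L_v$ in $\mathrm{Gal}(M)$ by choosing an isomorphism of fibre functors.

### 2. When the formal group is the whole group.

**2.1.** We begin with the simplest modules.

**Lemma 2.1.1.** *If $\Sigma(P)=\emptyset$ and $P$ has zero slopes, every submodule of $P\otimes F_v$ is defined over $K$.*

*Proof.* By 1.1 and 1.2, $P$ is the generic fibre of a $\sigma$-stable vector bundle $\mathcal E$ on $\mathbf P^1$. For large $n$, the finite-dimensional $\sigma$-stable space $V=H^0(\mathcal E(n\infty))$ spans $P$. Taking inverse images, we may assume that $P=K\otimes_{\mathbf C}V$. Taking an exterior power, we may assume that the submodule is a line.

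Choose a basis $e_i$ of $V$ in which $\sigma$ is upper triangular. Write a generator of the line as $f=\sum_{i\le j}f_ie_i$ with $f_j=1$. Comparing coefficients of $e_j$ in $\sigma f=uf$ gives $u\in\mathbf C$. So the $f_i$ span a $\sigma$-stable $\mathbf C$-space, and $p(\sigma)f_i=0$ for some nonzero polynomial $p$ with constant coefficients.

For a dilation, $p(q^n)=0$ for only finitely many $n$, so $f_i$ is a Laurent polynomial.

For a translation, write $p(T)=(T-1)^sp_1(T)$ with $p_1(1)\neq0$. If the non-polynomial part of $f_i$ began with $x^{-d}$, that of $p(\sigma)f_i$ would begin with a nonzero multiple of $x^{-d-s}$. So $f_i$ is a polynomial. ∎

**2.2.** It is enough to impose the condition on slopes on the adjoint representation.

**Proposition 2.2.1.** *Let $H=\mathrm{Gal}(M)$. If $\Sigma(M)=\emptyset$ and the module corresponding to $\mathrm{Lie}\,H$ has zero slopes, then $L_\infty=H$.*

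*Proof.* The image of $\nu_v$ lies in $H^0$, so the representations of $H/H^0$ have zero slopes. Lemma 2.1.1 and I.2.1 *d)* give $H=H^0L_v$.

By hypothesis $\nu_v$ acts trivially on $\mathrm{Lie}\,H$, so it centralizes $H^0$. It also centralizes $L_v$. It is therefore central in $H$. This means that for every $P\in\langle M\rangle$ the slope decompositions are defined over $K$, and are compatible with one another.

Write $P=\bigoplus P_\mu$ according to the slopes at $\infty$. In the case of a dilation, decompose $P_\mu$ further according to the slopes at $0$. The determinant of each piece has no singular point, so it has a multiplier $cx^d$. The two slopes of the piece are therefore opposite, and $P_\mu$ is pure at $0$ too. In both cases, $\mathrm{End}\,P_\mu$ satisfies the hypotheses of 2.1.1.

Let $Q\subset P\otimes F$ be a rank one submodule. It lies in one $P_\mu\otimes F$. The submodule
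$$\mathrm{Hom}_F(P_\mu\otimes F,Q)\subset(\mathrm{End}\,P_\mu)\otimes F$$
is defined over $K$. So is $Q$, which is the sum of the images of its elements. We conclude by I.2.1 *d)*. ∎

### 3. The criterion and two applications.

**3.1.** We can now combine the local invariants with Goursat's argument.

**Theorem 3.1.1.** *Let $M,N$ be $\sigma$-modules. Suppose that*

*i) no object of $\langle M\rangle\cap\langle N\rangle$ has a singular point;*

*ii) every common subquotient of $\mathrm{End}\,M$ and $\mathrm{End}\,N$ has zero slopes.*

*Then $\mathcal S(M)$ and $\mathcal S(N)$ are linearly disjoint over $K$.*

*Proof.* Apply 2.2.1 to a faithful representation of the group $H$ of I.3.2. Then apply I.3.2.1. ∎

**3.2. Commuting operators.** Let $\gamma$ be another operator. Applying $\gamma$ to the matrix of a $\sigma$-module $N$ gives a $\gamma\sigma\gamma^{-1}$-module $\gamma N$, and $\mathcal S(\gamma N)=\gamma\mathcal S(N)$.

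**Proposition 3.2.1.** *Suppose that $\sigma,\gamma$ are incommensurable, and are both translations or both dilations. For any $\sigma$-modules $M,N$, the algebras $\mathcal S(M)$ and $\gamma^m\mathcal S(N)$ are linearly disjoint for all but finitely many $m\in\mathbf Z$.*

*Proof.* The group generated by $\sigma$ and $\gamma$ is $\mathbf Z^2$, and it acts freely on $X$. Hence $\Sigma(M)$ meets $\Sigma(\gamma^mN)=\gamma^{-m}\Sigma(N)$ for only finitely many $m$. This gives condition *i)*.

Suppose that *ii)* fails for infinitely many $m$. For each of them, $\mathrm{End}\,M$ and $\gamma^m\mathrm{End}\,N$ share a simple constituent with a nonzero slope. Both $\mathrm{End}\,M$ and $\mathrm{End}\,N$ have finitely many simple constituents. So there is a module $P$ with a nonzero slope at some $v$ such that $\gamma^aP\simeq P$ for some $a\ne0$.

Let $u\in F_v^\times$ be a multiplier of the determinant of that slope component. Then
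$$\gamma^a(u)/u=\sigma(w)/w\quad\text{for some }w\in F_v^\times.$$
Let $x^d$ and $x^e$ be the leading monomials of $u$ and $w$; here $d\neq0$. For dilations, the constant terms give $q_\gamma^{ad}=q_\sigma^e$. For translations, the coefficients of $1/x$ give $ad\,h_\gamma=e\,h_\sigma$. In both cases $\gamma^{ad}=\sigma^e$, a contradiction. ∎

**3.3. Translations moved by a dilation.** Conjugation by a dilation changes the step of a translation, but the new step may be commensurable with the old one. This calls for a second argument.

**Proposition 3.3.1.** *Let $M,N$ be saturated modules for translations of steps $h,h'$, and let $\gamma$ be a dilation. Among the integers $m$ for which the step of $\gamma^mN$ is a rational multiple of $h$, all but finitely many have the property that $\mathcal S(M)$ and $\gamma^m\mathcal S(N)$ are linearly disjoint.*

*Proof.* Choose $C$ bounding the numbers of orbits in $\Sigma(M)$ and $\Sigma(N)$, and the absolute values of the degrees of the slope components of $\mathrm{End}\,M$ and $\mathrm{End}\,N$. The same bounds hold for $\gamma^mN$.

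Write the steps of $M$ and $\gamma^mN$ as $b\eta$ and $a\eta$, with $a,b$ coprime integers. The ratios $a/b=q^{-m}h'/h$ are distinct for distinct $m$. We may therefore assume that
$$\max(|a|,|b|)>C.$$
Regard both modules as modules $M',N'$ for the step $ab\eta$. This can only enlarge their algebras of solutions. We check the conditions of 3.1.1 for $M',N'$.

By saturation, an object $P$ of $\langle M'\rangle\cap\langle N'\rangle$ comes from some $P_1\in\langle M\rangle$, and also from some $P_2\in\langle\gamma^mN\rangle$. The set $\Sigma(P)=\Sigma(P_1)=\Sigma(P_2)$ is invariant under translation by $b\eta$ and by $a\eta$, hence by $\eta$. If nonempty, it contains at least $|b|$ orbits of step $b\eta$ and at least $|a|$ orbits of step $a\eta$. This contradicts the choice of $C$, and proves *i)*.

Suppose moreover that $P$ is a common subquotient of $\mathrm{End}\,M'$ and $\mathrm{End}\,N'$. Then $P_1,P_2$ are subquotients of $\mathrm{End}\,M$ and $\mathrm{End}\,\gamma^mN$. The degree of a slope component of $P$ is
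$$d=ad_1=bd_2,$$
where $d_1,d_2$ are the degrees of the corresponding components of $P_1,P_2$. We have $|d_1|,|d_2|\le C$, while $b\mid d_1$ and $a\mid d_2$. Thus $d=0$, which proves *ii)*. ∎

### 4. Differentially algebraic series.

**4.1.** This section uses two further results.

*a)* A series in $F$ which satisfies a linear $\sigma$-equation and an algebraic differential equation over $K$ belongs to $K$ ([ADH21], Theorem 1.2; for dilations, change $x$ into $1/x$).

*b)* A $\sigma$-module over $F$ becomes, over some $F'=F(x^{1/s})$, a direct sum of modules $\ell\otimes U$, where $\ell$ has rank one and $U$ is a successive extension of trivial modules. See [Pr83] and [vdPS97], Chapter 6, for translations, and [SV03] for dilations.

We strengthen *a)* by means of the prolongations of [HS08].

**Theorem 4.1.1.** *The algebras $\mathcal D$ and $\mathcal S_\sigma$ are linearly disjoint over $K$.*

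*Proof.* By I.3.1.2 it suffices to show, for every $M$, that $G'=\mathrm{Gal}(M\otimes\mathcal D)$ equals $G=\mathrm{Gal}(M)$. Replacing $M$ by a faithful representation of $G/\bigcap_g gG'g^{-1}$, we may assume that $G'$ contains no nontrivial normal subgroup of $G$.

Choose $P\in\langle M\rangle$ and a rank one submodule $Q\subset P\otimes\mathcal D$ such that $G'$ is the stabilizer of $\omega Q$. We must show that $Q$ is defined over $K$.

*Prolongations.* Let $\partial$ be $d/dx$ for a translation and $x\,d/dx$ for a dilation. It commutes with $\sigma$. For a module $V$, let $V_n$ be its base change along
$$\exp(\varepsilon\partial):K\to K[\varepsilon]/(\varepsilon^{n+1}),$$
regarded as a $\sigma$-module over $K$ with an action of $\varepsilon$. The functor $V\mapsto V_n$ is exact, and respects tensor products and duals taken over $K[\varepsilon]/(\varepsilon^{n+1})$. These are subquotients of tensor constructions over $K$. Hence $V_n\in\langle M_n\rangle$ whenever $V\in\langle M\rangle$.

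Put $G_n=\mathrm{Gal}(M_n)$. For $n\ge1$, an element of the kernel of $G_n\to G_{n-1}$ acts on each $\omega V_n$ as $1+\varepsilon^n\xi_V$. The $\xi_V\in\mathrm{End}(\omega V)$ are natural in $V$ and satisfy the Leibniz rule on tensor products. The kernel is thus identified with a $G$-stable subspace $\mathfrak n_n\subset\mathrm{Lie}\,G$.

*The dimensions of the $G_n$ are bounded.* Let $z$ be the coordinate vector of a generator of $Q$. The submodule $Q_n\subset P_n\otimes\mathcal D$ is defined over $K(z,\partial z,\dots,\partial^nz)$. These fields have bounded transcendence degree, because $z$ has entries in $\mathcal D$. By I.3.3.1, the numbers $d_n=\dim(G_n\cdot\omega Q_n)$ are bounded.

Reduction modulo $\varepsilon^n$ maps the $n$-th orbit onto the preceding one. Its fibre through $\omega Q_n$ contains the orbit of $1+\varepsilon^n\mathfrak n_n$. That orbit has positive dimension unless $\mathfrak n_n$ stabilizes $\omega Q$. Hence $\mathfrak n_n\subset\mathrm{Lie}\,G'$ for large $n$. Being $G$-stable, $\mathfrak n_n$ then lies in the Lie algebra of $\bigcap_g gG'g^{-1}$, which is zero. So $\dim G_n$ is bounded.

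If $f\in\mathcal S(M)$, prolonging a map whose image contains $f$ shows that $f,\partial f,\dots,\partial^nf\in\mathcal S(M_n)$. By I.3.3.1, $f$ is differentially algebraic. Now *a)* gives
$$\mathcal S(M)=K.$$

*Descent of $Q$.* Extend $Q$ to $F$. Its dual is a quotient of $P^\vee\otimes F$. By *b)*, over some $F'=F(x^{1/s})$ it is also a submodule of $P^\vee\otimes F'$. So $Q\otimes P^\vee\otimes F'$ has a nonzero $\sigma$-fixed vector.

The decomposition $F'=\bigoplus_j x^{j/s}F$ is $\sigma$-stable. We may therefore take this vector of the form $x^{j/s}e\otimes e'$, where $e$ generates $Q$ and $e'\in P^\vee\otimes F$. Its $s$-th tensor power is a fixed vector of $(P\otimes P^\vee)^{\otimes s}\otimes F$. The coordinates of that vector belong to $\mathcal S(M)=K$. Hence the ratios of the coordinates of $e$ belong to $K$. ∎

## § III. Several operators.

*In this chapter $B$ is either $K$ or $\mathcal D$. Both fields are preserved by all operators.*

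### 1. Mixing.

**1.1.** For a finite set $A\subset F$, put $t(A)=\mathrm{trdeg}_BB(A)$. A family of subsets of $F$ is *independent* if $t(\bigcup A_i)=\sum t(A_i)$ whenever the $A_i$ are finite subsets of finitely many distinct members. This is the usual algebraic disjointness over $B$. It passes to subsets and is preserved by operators.

A $\gamma$-stable subalgebra $R\subset F$ is *$\gamma$-mixing* if, for all finite $A,A'\subset R$, the sets $A$ and $\gamma^mA'$ are independent for all large $m$.

The next lemma is the argument known in model theory as finiteness of weight.

**Lemma 1.1.1.** *Let $R$ be $\gamma$-mixing. Let $E\subset F$ be an extension of $B$ of finite transcendence degree $e$, with $\gamma E\subset E$. Then $E$ and $R$ are independent.*

*Proof.* Otherwise there is a finite $A\subset R$ with $t(A)=d$ and $\mathrm{trdeg}_EE(A)\le d-1$. Since $\gamma^mE\subset E$, each $\gamma^mA$ has the same two properties.

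By mixing, we can choose successively $m_1,\dots,m_n$ so that the sets $\gamma^{m_j}A$ are independent. Their union has transcendence degree $nd$ over $B$, and at most $n(d-1)$ over $E$. Thus $nd\le e+n(d-1)$, which fails for $n>e$. ∎

**1.2.** Chapter II supplies the mixing algebras.

**Proposition 1.2.1.** *Let $\mathfrak C$ be a set of commensurability classes such that the family $(\mathcal S_c)_{c\in\mathfrak C}$ is independent. Let $\gamma$ be an operator whose class is not in $\mathfrak C$. Assume one of the following:*

*i) $\gamma$ is a translation, and $\mathfrak C$ consists of classes of translations;*

*ii) $\gamma$ is a dilation, and $\mathfrak C$ contains all classes of translations.*

*Then the algebra $R$ generated by the $\mathcal S_c$, $c\in\mathfrak C$, is $\gamma$-mixing.*

*Proof.* In both cases $\gamma$ permutes the algebras $\mathcal S_c$, $c\in\mathfrak C$. It suffices to consider finite unions $A=\bigcup A_c$ and $A'=\bigcup A'_c$ of finite sets $A_c,A'_c\subset\mathcal S_c$.

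Fix two classes $c,c'$ that occur. We claim that, for large $m$, the sets $A_c$ and $\gamma^mA'_{c'}$ are independent whenever $\gamma^m\mathcal S_{c'}=\mathcal S_c$.

Over $K$, this follows from II.3.2.1 if $c$ and $\gamma$ are of the same kind. Otherwise $c,c'$ are classes of translations and $\gamma$ is a dilation. We then place $A_c,A'_{c'}$ in the solution algebras of saturated modules (I.2.2), and apply II.3.3.1. Over $\mathcal D$, the claim follows from the case of $K$: both sets lie in $\mathcal S_c$, where transcendence degrees over $K$ and over $\mathcal D$ agree by II.4.1.1.

Only finitely many pairs $c,c'$ occur, so the claim holds for all of them when $m$ is large. Group the elements of $A\cup\gamma^mA'$ by class. The independence of the $\mathcal S_c$ gives
$$t(A\cup\gamma^mA')=\sum_ct(A_c)+\sum_{c'}t(\gamma^mA'_{c'})=t(A)+t(\gamma^mA').\qquad∎$$

### 2. The independence theorems.

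**2.1.** We add one class at a time.

**Theorem 2.1.1.** *The family of all the algebras $\mathcal S_c$ is independent over $B$.*

*Proof.* In the situation of 1.2.1, every finite subset of $\mathcal S_\gamma$ lies in a finitely generated $\gamma$-stable extension of $B$. By 1.1.1, $\mathcal S_\gamma$ is independent of $R$. So the family remains independent when the class of $\gamma$ is added to $\mathfrak C$.

Starting from the empty set, case *i)* gives independence for every finite set of classes of translations, hence for all of them. Case *ii)* then allows us to add any finite number of classes of dilations. ∎

**2.2. Proof of Theorems A and B.** Take $B=\mathcal D$ in 2.1.1 and combine it with II.4.1.1. It follows that $\mathcal D,\mathcal S_{\sigma_1},\dots,\mathcal S_{\sigma_r}$ are independent over $K$.

By I.1.1.1, the fraction field of each $\mathcal S_{\sigma_i}$ is a regular extension of $K$. A regular extension that is algebraically disjoint from another extension is linearly disjoint from it ([La02], VIII, §4). Applying this to one factor after another gives the injectivity in Theorem A. The last assertion of that theorem follows, since each $f_i$ is transcendental over $K$ by I.1.1.1.

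For Theorem B take $B=K$. If $\gamma$ is a dilation, let $\mathfrak C$ consist of all classes other than that of $\gamma$. If $\gamma$ is a translation, let it consist of all other classes of translations. By 2.1.1 and 1.2.1, the corresponding algebra $R$ is $\gamma$-mixing. By 1.1.1 it is independent of $E$. Regularity gives injectivity as before. ∎

### 3. Examples and limits.

**3.1. An example.** Let $\beta(x)=\sum b_nx^{-n}$, where $b_n$ is the number of partitions of a set with $n$ elements. It satisfies $\beta(x+1)=1+\beta(x)/x$. The six series
$$T_2,\quad T_3,\quad T_6,\quad \beta(x),\quad \beta\!\left(\frac{x}{\sqrt2}\right),\quad \beta\!\left(\frac{x}{1+\sqrt2}\right)$$
diverge, so none is rational. They belong to pairwise incommensurable operators. They are therefore algebraically independent over the field of all differentially algebraic series. The relations among the three multipliers and among the three steps cause no difficulty.

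**3.2. Puiseux series.** For dilations alone, one may change $x$ into $1/x$ and extract a root of $x$. Theorem A then takes the following form, in the setting of [ADHW24].

**Corollary 3.2.1.** *Let $q_1,\dots,q_r\in\mathbf C^*$, $r\ge2$, be pairwise multiplicatively independent, and put $K_*=\bigcup_n\mathbf C(x^{1/n})$. For each $i$, let $f_i\notin K_*$ be a Puiseux series at $0$ satisfying a linear $q_i$-difference equation over $K_*$. Then $f_1,\dots,f_r$ are algebraically independent over $K_*$.*

*Proof.* Choose $n$ so that the series and the coefficients of their equations involve only powers of $x^{1/n}$. Apply Theorem A in the variable $y=x^{-1/n}$, and note that $K_*$ is algebraic over $\mathbf C(y)$. ∎

No condition on the moduli of the $q_i$ or of their conjugates is needed. In particular, non-rational basic hypergeometric series in pairwise multiplicatively independent bases are algebraically independent, whether or not they converge.

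**3.3. Limits.** Incommensurability cannot be weakened, since commensurable operators have the same algebra of solutions. The proof does not treat dilations with different finite fixed points, nor two nonlinear difference equations at once.
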